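\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,a4wide,hyperref}

\newtheorem*{mainthm}{Main theorem}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\fX}{\mathfrak X}
\newcommand{\fU}{\mathfrak U}
\newcommand{\fE}{\mathfrak E}
\newcommand{\fG}{\mathfrak G}
\newcommand{\fT}{\mathfrak T}
\newcommand{\Kb}{\overline K}
\newcommand{\red}{\mathrm{red}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Gal}{Gal}
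\DeclareMathOperator{\rk}{rk}

\title{The Enriques--Kodaira classification of $p$-adic analytic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By the work of Ueno and Mitsui, a smooth proper rigid analytic surface of
positive algebraic dimension is projective or elliptic. We treat the remaining
case over a finite extension of $\Q_p$. After extension of scalars, a surface
with no non-constant meromorphic function is a blow-up of an abeloid surface, of
a K3 surface or of a surface of class VII. No hypothesis is made on the
reduction of the surface.

\medskip
\noindent\textsc{R\'esum\'e.}
D'apr\`es Ueno et Mitsui, une surface analytique rigide propre et lisse de
dimension alg\'ebrique non nulle est projective ou elliptique. Nous traitons le
cas restant sur une extension finie de $\Q_p$. Apr\`es extension des scalaires,
une surface sans fonction m\'eromorphe non constante est un \'eclatement d'une
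surface ab\'elo\"ide, d'une surface K3 ou d'une surface de classe VII. Aucune
hypoth\`ese n'est faite sur la r\'eduction de la surface.
\end{abstract}

\maketitle

Let $p$ be a prime number, $K$ a finite extension of $\Q_p$, and $X$ a smooth,
proper and geometrically connected rigid analytic space of dimension two over
$K$; we call such a space a \emph{surface}. Denote by $\omega$ its canonical
bundle and put
$$q=\dim H^1(X,\cO),\qquad h=\dim H^0(X,\Omega^1),\qquad p_g=\dim H^0(X,\omega).$$
By \cite{Sch}, the first Betti number $b_1=\dim H^1(X_{\Kb},\Q_p)$ equals $q+h$.
Denote by $a(X)$ the algebraic dimension of $X$, that is, the transcendence
degree of its field of meromorphic functions. The surface is projective if
$a(X)=2$, and has an elliptic fibration if $a(X)=1$ \cite{Ue,Mi2}. We say that
$X$ is \emph{abeloid} if it is a rigid analytic group, that it is a \emph{K3
surface} if $\omega\simeq\cO$ and $q=0$, and that it is \emph{of class VII} if
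$b_1=1$ and $H^0(X,\omega^m)=0$ for all $m\geq1$. This article classifies the
surfaces with $a(X)=0$.

\begin{mainthm}
Suppose that $a(X)=0$. After a finite extension of $K$, the surface $X$ is
obtained by successively blowing up points from an abeloid surface, a K3 surface
or a surface of class~VII.
\end{mainthm}

Up to blow-ups and extension of scalars, every $p$-adic surface is therefore
projective, elliptic, abeloid, K3 or of class VII, exactly as over $\mathbb C$.

\begin{remark}
The three cases occur: take the quotient of $\Gm^2$ by a general lattice, its
Kummer surface, and a general Hopf surface \cite{Vo}. As in Kodaira's table,
class VII is defined by numerical invariants, and we do not study its finer
structure. Our proof uses that $K$ has characteristic zero and finite residue
field.
\end{remark}

Over $\mathbb C$ the theorem is due to Kodaira \cite{Ko}; see also
\cite[ch.~VI]{BHPV}. Ueno \cite{Ue} began the study of its rigid analogue, and
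Mitsui \cite{Mi1,Mi2} constructed minimal models and treated algebraic
dimensions one and two in all characteristics. In algebraic dimension zero,
Kodaira relies on complex conjugation, the signature theorem, Lefschetz's theorem
on $(1,1)$-classes and the periods of $1$-forms, none of which is available here.
The closest substitute is the Picard variety, which Hartl and L\"utkebohmert
\cite{HL} constructed for spaces with a strictly semistable formal model. Hansen
and Li \cite{HaLi} deduced that $h\leq q$ for such spaces, and showed that $h=q$
for spaces with projective reduction. The existence of semistable models is a
conjecture, even for surfaces. We follow the construction of \cite{HL}, but we
have to do without this hypothesis.

Here is the plan of the proof. We choose a regular formal model of $X$ and apply
the Hodge index theorem to each component of its special fibre. If there are $n$
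components, we obtain a quadratic space with $n$ positive squares. The vertical
divisors span an isotropic subspace of dimension $n-1$, and the loops of the dual
complex give further isotropic classes. There is room for at most one more
dimension, and if the loops do not supply it then the special fibre carries a
line bundle of positive square. This count replaces the signature theorem. The
quadratic space is familiar from degenerations of K3 surfaces \cite{FS}.

We then construct a family of line bundles on $X$ parametrized by the quotient of
a Raynaud extension of dimension $q$ by a discrete group. The rank of this group
falls short of the toric rank by $q-h$, and the preceding count gives
$$h\leq q\leq h+1 .$$
From there, Kodaira's arguments with the Riemann--Roch formula dispose of most
cases.

The case $q=2$, $h=1$ is the delicate one. The family of line bundles is then
parametrized by an extension of an elliptic curve $E$ by $\Gm$, and it gives a
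morphism to the dual curve only on an infinite cyclic cover of $X$. We must show
that the extension class is torsion. The analogous statement fails in higher
dimension \cite[\S5]{HaLi}. We prove it by applying the index count to the
reduction of this morphism, and comparing the result with Serre duality by means
of the $p$-adic exponential.

\section{Intersection numbers on formal models}

\subsection{Reminders}
Let $\cO_K$ be the ring of integers of $K$, $\varpi$ a uniformizer and $k$ the
residue field. A \emph{model} of $X$ is an admissible formal $\cO_K$-scheme $\fX$
with generic fibre $X$. Its special fibre $Y$ is proper \cite{Lu}. Finitely many
line bundles on $X$ always extend to some model, and Euler characteristics can be
computed on $Y$. Thus $\chi$ is a polynomial function of degree at most two on
$\Pic(X)$, and its quadratic part defines the intersection product. Serre duality
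\cite{vdP} then gives
$$\chi(L)=\chi(\cO)+\tfrac12\,(L^2-L\cdot\omega).$$

Denote by $\Pic^\tau(\fX)$ the group of line bundles on $\fX$ which are
numerically trivial on $Y$. As $k$ is finite, the numerically trivial line
bundles on a proper $k$-scheme form a finite group
\cite[XIII, 4.6 and 4.7]{SGA6}. The exponential gives an exact sequence of
Zariski sheaves on $\fX$
\begin{equation}\label{eq_exp}
0\longrightarrow p^2\cO\xrightarrow{\ \exp\ }\cO^\times\longrightarrow
(\cO/p^2)^\times\longrightarrow 1 .
\end{equation}

\begin{lemma}\label{lem_exp}
The map $\exp:H^1(\fX,p^2\cO)\to\Pic^\tau(\fX)$ has finite kernel and cokernel.
If $p_g=0$, every line bundle on $Y_\red$ has a positive power which extends to
$\fX$.
\end{lemma}

\begin{proof}
The coherent cohomology groups of $\fX/p^2$ are finite. Hence
$H^0(\fX,(\cO/p^2)^\times)$ is finite, and $\Pic(\fX/p^2)\to\Pic(Y_\red)$ has
finite kernel and cokernel. If $p_g=0$, the group $H^2(\fX,p^2\cO)$ is finite too.
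Both assertions now follow from \eqref{eq_exp}.
\end{proof}

\begin{proposition}\label{prop_model}
Every model of $X$ is dominated by a regular model whose reduced special fibre is
a divisor with strict normal crossings.
\end{proposition}

\begin{proof}
The ring $A$ of an affine open subset of a model is excellent, and passing to a
smaller formal open subset does not change the completed local rings. We may
assume that the model is normal. Its singular locus is then a closed subset of
dimension at most one of the special fibre. At the generic point of a singular
curve, Lipman's resolution \cite{Li} is the blow-up of an ideal primary to the
maximal ideal. This ideal extends to a coherent open ideal of the model,
cosupported on the curve. Once these ideals are blown up, the singular locus lies
over finitely many closed points of the initial model.

Let $x$ be one of them and $\Spf A$ a neighbourhood containing no other. Over
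$\Spf A$, our model is the completion of a blow-up $Z$ of $\Spec A$. By
\cite[th.~1.1]{CP}, the reduced excellent threefold $Z$ has a proper resolution
which is an isomorphism over its regular locus. This modification is trivial away
from the fibre of $x$, so its completion glues with the rest of the model. We
obtain a regular model.

Finally, we apply to the reduced special fibre the canonical embedded resolution
of two-dimensional subschemes of regular excellent schemes \cite{CJS}, on each
affine open subset. The algorithm commutes with localization. Its centres lie in
the special fibre and are determined by Hilbert--Samuel strata and by the
exceptional divisors, so they depend only on the formal scheme. The local
resolutions therefore glue.
\end{proof}

We call such a model \emph{good} if moreover the connected components of all
intersections of components of $Y$ are geometrically connected. This holds after
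an unramified extension of $K$.

\subsection{The dual complex}\label{par_dual}
Let $\fX$ be a good model, with special fibre $Y=\sum_{i=1}^n m_iY_i$ and dual
complex $\Delta$. An edge $e$ of $\Delta$ corresponds to a double curve $C_e$, and
a triangle to a triple point. Let $N^1(Y_i)$ be the space of $\Q$-divisors on
$Y_i$ modulo numerical equivalence, and put
$$N=\bigoplus_i N^1(Y_i),\qquad
\langle\alpha,\beta\rangle=\sum_i m_i\,\alpha_i\cdot\beta_i .$$
By the Hodge index theorem, this form is non-degenerate and has exactly $n$
positive squares. Let $N_0$ be the subspace defined by
$\alpha_i\cdot C_e=\alpha_j\cdot C_e$ for all edges $e:i\to j$. A line bundle on
$Y$ has a class $\alpha\in N_0$. If it comes from a line bundle on $\fX$ with
generic fibre $L$, then $L^2=\langle\alpha,\alpha\rangle$.

Let $C^1\supset Z^1\supset B^1$ be the spaces of rational $1$-cochains, cocycles
and coboundaries of $\Delta$. Define $\theta:C^1\to N$ by
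$$\theta(c)_i=\sum_{e:i\to j}m_j\,c_e\,C_e ,$$
and put $R=\theta(Z^1)$ and $R_0=\theta(B^1)$. As $Y$ is a principal divisor, the
vertical divisor $\sum m_i\varphi(i)Y_i$ has class $\theta(d\varphi)$.

We have $H^1_{\mathrm{Zar}}(Y,\Z)=H^1(\Delta,\Z)$. An integral cocycle $c$ thus
defines a locally trivial $\Z$-cover $\widetilde\fX\to\fX$, with generic fibre
$\widetilde X$ and generator $\sigma$. For $z\in\Gm$, the functions $u$ on
$\widetilde X$ such that $\sigma^*u=zu$ form a line bundle $L_c(z)$ on $X$, which
depends analytically and multiplicatively on $z$. On the dual complex of
$\widetilde\fX$ we can write $c=d\varphi$, with $\varphi$ integral and
$\varphi\circ\sigma=\varphi+1$. The functions $u$ such that $\sigma^*u=\varpi u$
and $\mathrm{div}(u)\geq\sum m_i\varphi(i)\widetilde Y_i$ form a line bundle on
$\fX$, of class $-\theta(c)$, which extends $L_c(\varpi)$. In particular, every
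element of $R$ has a positive multiple which is the class of a line bundle on
$\fX$.

\begin{proposition}\label{prop_index}
The space $R/R_0$ has dimension at most one. If $R=R_0$, some $\alpha\in N_0$
satisfies $\langle\alpha,\alpha\rangle>0$. If $R\neq R_0$, every $\alpha\in N_0$
with $\langle\alpha,\alpha\rangle=0$ belongs to $R$.
\end{proposition}

\begin{proof}
Choose an orientation of each edge. For $\alpha\in N$ and $c\in C^1$ we have
$$\langle\alpha,\theta(c)\rangle
=\sum_{e:i\to j}m_im_j\,c_e\,(\alpha_i\cdot C_e-\alpha_j\cdot C_e),$$
so $N_0=\theta(C^1)^\perp$. Fix $e:i\to j$. The relation $Y\cdot C_e=0$ reads
$(m_iY_i+m_jY_j)\cdot C_e=-\sum m_l$, the sum being over the triangles $(ijl)$
containing $e$. The self-intersection of $C_e$ is $Y_j\cdot C_e$ on $Y_i$ and
$Y_i\cdot C_e$ on $Y_j$. Hence
$$\theta(c)_i\cdot C_e-\theta(c)_j\cdot C_e=-\sum m_l\,(c_{ij}+c_{jl}+c_{li}),$$
and, summing now over all triangles,
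$$\langle\theta(c),\theta(c)\rangle
=-\sum_{(ijl)}m_im_jm_l\,(c_{ij}+c_{jl}+c_{li})^2 .$$
The form is therefore negative semi-definite on $\theta(C^1)$, with radical $R$.
Being isotropic, $R$ has dimension at most $n$.

Suppose that $\theta(d\varphi)=0$. At a vertex $i$ where $\varphi$ is minimal,
the divisor $\theta(d\varphi)_i$ is effective and numerically trivial, hence
zero. So $\varphi$ is minimal at the neighbouring vertices, and it is constant.
This gives $\dim R_0=n-1$ and the first assertion.

The space $R^\perp/R$ is non-degenerate and has $n-\dim R$ positive squares. It
is the orthogonal sum of $N_0/R$ and of the negative definite space
$\theta(C^1)/R$. The other two assertions follow.
\end{proof}

\begin{corollary}\label{cor_positive}
If $p_g=0$ and $H^1(\Delta,\Z)=0$, there is a line bundle $L$ on $X$ with
$L^2>0$.
\end{corollary}

\begin{proof}
We have $R=R_0$, so there are line bundles $L_i$ on the $Y_i$ whose class lies in
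$N_0$ and has positive square. The restrictions of $L_i$ and $L_j$ to a double
curve have the same degree. As $k$ is finite, they become isomorphic when all the
$L_i$ are raised to a suitable power. Choose isomorphisms. The cocycle condition
at a triple point fails by an element of $k^\times$, so it holds for a further
power. We obtain a line bundle on $Y_\red$, a power of which extends to $\fX$ by
Lemma~\ref{lem_exp}.
\end{proof}

\section{Line bundles and the first Betti number}

\subsection{Choice of a model}\label{par_choice}
In this section $X$ is an arbitrary surface. We enlarge $K$ freely and fix a point
of $X(K)$. Put $\Pic(X_{\Kb})=\varinjlim\Pic(X_{K'})$, where $K'$ runs over the
finite extensions of $K$; its Galois invariants are $\Pic(X)$. By \cite{Sch}, the
groups $H^i(X_{\Kb},\mu_p)$ are finite and $V=H^1(X_{\Kb},\Q_p(1))$ is a de Rham
representation of dimension $q+h$. By Kummer theory, $\Pic(X_{\Kb})/p$ is finite
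and $V$ is the rational Tate module of $\Pic(X_{\Kb})$.

By Hartl's theorem \cite{Ha}, after a finite extension there is a surjective
\'etale morphism $U\to X$ such that $U$ has a quasi-compact strictly semistable
formal model $\fU$. We may take $\fU$ affine. By the flattening theorem
\cite[th.~5.2]{BL2}, the morphism $U\to X$ extends to a flat morphism
$\fU_1\to\fX_1$, where $\fX_1$ is a model of $X$ and $\fU_1$ is an admissible
blow-up of $\fU$. This morphism is surjective and quasi-finite. By the reduced
fibre theorem \cite{BLR}, the normalization of $\fX_1$ over a suitable finite
extension has geometrically reduced special fibre. We replace $\fX_1$ by this
model, and $\fU_1$ and $\fU$ by their base changes. The formal schemes $\fX_1$
and $\fU$ are now normal over every finite extension $K'$. Put
$$P_0=\varinjlim\Pic^\tau(\fX_1\otimes\cO_{K'}).$$

\begin{lemma}\label{lem_inj}
The map $P_0\to\Pic(X_{\Kb})$ is injective.
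\end{lemma}

\begin{proof}
An element of the kernel is given by a vertical Cartier divisor $D$. Adding a
multiple of the special fibre, which is reduced, we may assume that $D$ is
effective and does not contain every component. If $D\neq0$, some component not
contained in $D$ meets $D$, and $D$ is not numerically trivial on it.
\end{proof}

Let $P_1$ be the group of elements of $\Pic(X_{\Kb})$ which have a positive power
in $P_0$, and put $Q=P_1/P_0$.

\begin{lemma}\label{lem_slopes}
There are integers $d,r\geq1$ such that $dQ$ is a subquotient of $(\Q/\Z)^r$. An
open subgroup of $\Gal(\Kb/K)$ acts trivially on $dQ$.
\end{lemma}

\begin{proof}
It suffices to construct a homomorphism $s:P_1\to(\Q/\Z)^r$, invariant under an
open subgroup, such that $L^d\in P_0$ whenever $s(L)=0$. Let $L\in P_1$. We work
over a finite extension $K'$, which we omit from the notation. Some power
$L^\nu$ extends to a bundle $\cM\in\Pic^\tau(\fX_1)$, unique by
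Lemma~\ref{lem_inj}. The group $H^1(\fU_1,\cO)$ is torsion because $U$ is
affinoid. By Lemma~\ref{lem_exp}, we may therefore increase $\nu$ so that the
pullback of $\cM$ to $\fU_1$ has a generator $w$. As a section of $L^\nu$ on $U$,
it is well defined up to $K'^\times$ and $\cO(\fU_1)^\times=\cO(\fU)^\times$.

Let $A$ be the localization of $\cO(\fU)$ at a point of the special fibre. Let
$x_1,\dots,x_l$ be local equations of the components through this point, chosen
on the strictly semistable model before base change. The ring $A$ is log regular.
By \cite[11.6 and 11.8]{Ka}, its class group is generated by the components of
the special fibre, and the units of $A[1/p]$ are generated by $K'^\times$,
$A^\times$ and the $x_i$. So $L$ has a generator $u$ over $A[1/p]$, and
$$u^\nu\in K'^\times A^\times\,x_1^{a_1}\cdots x_l^{a_l}\,w .$$
The classes $(a_i-a_j)/\nu\in\Q/\Z$ are independent of all choices and additive
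in $L$. They are locally constant along $x_i=x_j=0$. There are finitely many
geometric double curves, so these classes define a homomorphism $s$, invariant
under the open subgroup which fixes all components and double curves.

Suppose that $s(L)=0$. We can multiply $u$ by a monomial so that the $a_i$ are all
equal, and $x_1\cdots x_l$ lies in $K'^\times A^\times$. By quasi-compactness,
after adjoining finitely many $\nu$-th roots to $K'$, we can thus choose $u$ at
every point so that $u^\nu\in A^\times w$. Next, extend $L$ to a reflexive sheaf
$\cL$ on $\fX_1$. Its reflexive power $\cL^{[\nu]}$ differs from $\cM$ by a
vertical Weil divisor. The coefficients of this divisor become divisible by $\nu$
after a ramified extension, so we may arrange that $\cL^{[\nu]}=\cM$.

Let $B$ be the completed local ring of $\fX_1$ at a closed point, and $B'$ that
of $\fU_1$ at a point above it. The ring $B$ is normal. The ring $B'$ is finite
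and free over $B$, of a rank $b$ which is bounded independently of the point and
of $K'$. Over $B'[1/p]$, the bundle $L$ has a generator whose $\nu$-th power
generates $\cM\otimes B'$. Its norm is a generator of $L^b$ over $B[1/p]$ whose
$\nu$-th power generates $\cM^b\otimes B$. This norm therefore generates
$\cL^{[b]}\otimes B$. If $d$ is a common multiple of the possible ranks, then
$\cL^{[d]}$ is invertible. It is numerically trivial since its $\nu$-th power is
$\cM^d$. Hence $L^d\in P_0$.
\end{proof}

Denote by $\mathbf{Pic}_X$ the functor of line bundles on $X\times S$ rigidified
along the base point, for $S$ a rigid space over $K$. Such bundles have no
non-trivial automorphisms, so $\mathbf{Pic}_X$ is a sheaf for the analytic
topology.

\begin{proposition}\label{prop_formal}
After a finite extension of $K$, there are a smooth commutative formal group
scheme $\fG$ with semi-abelian special fibre and a rigidified line bundle on
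$\fX_1\times\fG$, multiplicative in the second variable. This bundle identifies
$\fG_\eta(\Kb)$ with a subgroup of finite index of $P_0$, and $\Lie\fG_\eta$ with
$H^1(X,\cO)$.
\end{proposition}

\begin{proof}
The schemes $\fX_1/\varpi^m$ are proper and flat over $\cO_K/\varpi^m$, with a
section and a geometrically reduced and connected fibre. Their Picard functors
are represented by group schemes locally of finite type \cite[th.~7.3]{Ar}. The
identity components form a formal group scheme topologically of finite type. Its
generic fibre is smooth, because $K$ has characteristic zero, and has tangent
space $H^1(X,\cO)$. Kill the $\varpi$-torsion and normalize. By \cite{BLR}, after
a finite extension the resulting model has geometrically reduced special fibre.
Its square is then normal, so the group law extends to it, and it is smooth. Let
$\fG$ be its identity component. The group $\fG_\eta(\Kb)$ has finite index in
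$P_0$ by \cite[XIII, 4.7]{SGA6}.

It remains to see that $\fG_k$ has no unipotent part. Otherwise multiplication by
$p$ on $\fG_k$ has an image of smaller dimension. Then $\fG(\bar k)/p$ is
infinite, and so are $\fG_\eta(\Kb)/p$ and $P_0/p$. Now $P_1/p$ injects into
$\Pic(X_{\Kb})/p$, so $P_1/p$ and $Q/p$ are finite. The $p$-primary part of $Q/dQ$
is therefore finite, and that of $dQ$ is artinian by Lemma~\ref{lem_slopes}. Thus
$Q[p]$ is finite. The exact sequence $Q[p]\to P_0/p\to P_1/p$ shows that $P_0/p$
is finite, a contradiction.
\end{proof}

\subsection{The lattice}\label{par_lattice}
Enlarge $K$ so that the Galois group acts trivially on $dQ$ and the maximal torus
of $\fG_k$ is split, of rank $t$. By rigidity of tori, it lifts to a formal torus
$\fT\subset\fG$, and $\fG/\fT$ is a formal abelian scheme. Let $T\simeq\Gm^t$ be
the analytic torus with the same group of cocharacters $X_*(T)$. The Raynaud
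extension \cite[\S1]{BL1} is the group
$$G=(\fG_\eta\times T)/\fT_\eta .$$
It has dimension $q$, and $G(K)/\fG_\eta(K)=X_*(T)$.

Let $\fX$ be a good model dominating $\fX_1$. The map $\fT_k\to\Pic_{Y_\red}$ is
trivial on each smooth proper surface $Y_i$, so it factors through the torus
$H^1(\Delta,\Z)\otimes\Gm$. Write $\lambda\mapsto c(\lambda)$ for the induced map
on cocharacters. We claim that the two families of line bundles $\lambda(z)$ and
$L_{c(\lambda)}(z)$ coincide on the circle $|z|=1$. If $z$ is a root of unity of
order prime to $p$, both extend to line bundles on $\fX$ of order prime to $p$
with the same restriction to $Y_\red$. The kernel of this restriction is a
pro-$p$ group, so they are equal. These points are Zariski dense in the circle,
and the claim follows from the seesaw principle.

The morphism $\fG_\eta\times T\to G$ has local sections. We therefore obtain a
homomorphism
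$$\iota:G\longrightarrow\mathbf{Pic}_X$$
which extends that of Proposition~\ref{prop_formal} and satisfies
$\iota(\lambda(z))=L_{c(\lambda)}(z)$ for all $z\in\Gm$. Let $\Lambda$ be the
kernel of $G(K)\to\Pic(X)$. By Lemma~\ref{lem_inj} it injects into $X_*(T)$. The
quotient $J=G/\Lambda$ is thus a rigid group, and $\iota$ factors through $J$.
Put
$$\delta=t-\rk\Lambda .$$

\begin{lemma}\label{lem_defect}
The group $\Pic(X)/\iota(\fG_\eta(K))$ is finitely generated. If
$\lambda\in X_*(T)$ satisfies $\theta(c(\lambda))\in R_0$, then
$\lambda\in\Lambda\otimes\Q$. In particular $\delta\leq1$.
\end{lemma}

\begin{proof}
The map $H^1(\fX_1,\cO)\to H^1(\fX,\cO)$ has finite cokernel. By
Lemma~\ref{lem_exp}, the image of $\fG_\eta(K)$ has finite index in
$\Pic^\tau(\fX)$. The map $\Pic(\fX)\to\Pic(X)$ is surjective since $\fX$ is
regular, and $\Pic(\fX)/\Pic^\tau(\fX)$ is finitely generated. This gives the
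first assertion.

If $\theta(c(\lambda))\in R_0$, then by paragraph~\ref{par_dual} a power of
$\iota(\lambda(\varpi))$ extends to a numerically trivial bundle on $\fX$. A
further power lies in $\iota(\fG_\eta(K))$, so a multiple of $\lambda$ comes from
$\Lambda$. Hence $\delta\leq\dim R/R_0$, and we apply
Proposition~\ref{prop_index}.
\end{proof}

\begin{proposition}\label{prop_betti}
We have $q-h=\delta$. Every surface therefore satisfies $h\leq q\leq h+1$.
\end{proposition}

\begin{proof}
Let $V_0\subset V$ be the rational Tate module of $\fG$, which is also that of
$G$. It has dimension $2q-t$. Since $\dim V=q+h$, we must show that
$\dim V/V_0=\rk\Lambda$. The quotient $V/V_0$ embeds in the rational Tate module
of $Q$, so the Galois group acts trivially on it. On the other hand $V$ has no
non-zero invariants, because $\Pic(X)$ has finite torsion by
Lemma~\ref{lem_defect}. Hence $V/V_0$ is isomorphic to
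$$W=\ker\bigl(H^1(K,V_0)\longrightarrow H^1(K,V)\bigr).$$
As $V$ is de Rham, $W$ lies in the subspace $H^1_g(K,V_0)$ of de Rham extensions.

Denote $p$-adic completion by a hat. The group $G(\Kb)$ is divisible, so we have
an injective Kummer map
$$\kappa:\widehat{G(K)}\otimes\Q\longrightarrow H^1(K,V_0).$$
Its source has dimension $q[K:\Q_p]+t$. Its image lies in $H^1_g$, since the
Kummer classes of integral points of a $p$-divisible group and of elements of
$K^\times$ are de Rham \cite[3.9 and 3.10]{BK}. By \cite[3.8 and 3.8.4]{BK},
$$\dim H^1_g(K,V_0)=\dim_{\Q_p}D_{\mathrm{dR}}(V_0)/\mathrm{Fil}^0
+\dim H^0(K,V_0)+\dim D_{\mathrm{cris}}(V_0^*(1))^{\varphi=1}.$$
The first term is $q[K:\Q_p]$ and the second is zero. The third is at most $t$,
because the Frobenius of an abelian variety over $k$ has no eigenvalue equal to
$1$. So $\kappa$ is an isomorphism onto $H^1_g(K,V_0)$.

A compatible system of $p$-power roots of $x\in\Lambda$ is sent by $\iota$ to an
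element of $V$ whose coboundary is $\kappa(x)$. Thus
$\kappa(\Lambda\otimes\Q_p)\subset W$. Conversely, let $x\in\widehat{G(K)}$ with
$\kappa(x)\in W$. After replacing $x$ by a multiple, its Kummer class vanishes in
$H^1(K,\Pic(X_{\Kb})[p^m])$ for every $m$. This means that $\iota(x)=0$ in
$\widehat{\Pic(X)}$. The image and the cokernel of $G(K)\to\Pic(X)$ have finite
torsion, so the sequence $0\to\Lambda\to G(K)\to\Pic(X)$ stays exact after
completion. Hence $x\in\Lambda\otimes\Z_p$, and $W=\kappa(\Lambda\otimes\Q_p)$.
\end{proof}

In particular, the rank of $\Lambda$ does not change when $K$ is enlarged.

\begin{corollary}\label{cor_alb}
If $h=q$, there are an abeloid variety $A$ of dimension $q$ and a morphism
$X\to A$ which induces an isomorphism on $H^1(\cO)$.
\end{corollary}

\begin{proof}
The lattice $\Lambda$ has full rank, so $J$ is abeloid. By \cite[\S2]{BL1}, the
translation invariant line bundles on $J$ are represented by an abeloid variety
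$A$, whose dual is $J$. The multiplicative line bundle on $X\times J$ defines a
morphism $X\to A$. The induced map from $H^1(A,\cO)=\Lie J$ to $H^1(X,\cO)$ is the
differential of $\iota$.
\end{proof}

\section{Classification of surfaces of algebraic dimension zero}

\subsection{Statement of the main theorem}
From now on $a(X)=0$. This property is preserved by finite extensions of $K$, by
blowing up or down, and by passing to a connected normal finite cover. We begin
with three observations which go back to Kodaira.

\begin{lemma}\label{lem_kodaira}
A vector bundle $F$ on $X$ satisfies $\dim H^0(X,F)\leq\rk F$; in particular
$p_g\leq1$ and $h\leq2$. Every line bundle $L$ satisfies $L^2\leq0$. There are only
finitely many irreducible curves on $X$, even over $\Kb$.
\end{lemma}

\begin{proof}
Take a maximal family of sections of $F$ with non-zero exterior product. By
Cramer's rule, any section is a combination of these with meromorphic, hence
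constant, coefficients. If $L^2>0$, the Riemann--Roch formula shows that $L^m$ or
$\omega\otimes L^{-m}$ has many sections for large $m$, which is impossible.

Let $C_1,\dots,C_m$ be distinct irreducible curves, with local equations $f_i$. A
linear relation $\sum a_i\,c_1(C_i)=0$ in $H^1(X,\Omega^1)$ gives a section of
$\Omega^1(\sum C_i)$ with polar part $\sum a_i\,df_i/f_i$. Independent relations
give independent sections, so $m\leq\dim H^1(X,\Omega^1)+2$. This bound does not
depend on $K$.
\end{proof}

A smooth rational curve of square $-1$ can be contracted to a smooth point
\cite{Ue,Mi1}, and this does not change $q$, $h$ or the plurigenera. After
enlarging $K$ and making finitely many contractions, we may therefore suppose that
$X$ is \emph{minimal}: all its curves are defined over $K$ and have rational
points, and none of them is a smooth rational curve of square $-1$. The main
theorem takes the following form.

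\begin{theorem}\label{thm_main}
Let $X$ be a minimal surface with $a(X)=0$. Then $q\leq2$, and after a finite
extension of $K$:
\begin{enumerate}
\item if $q=0$, then $X$ is a K3 surface;
\item if $q=2$, then $X$ is an abeloid surface;
\item if $q=1$, then $X$ is of class VII.
\end{enumerate}
\end{theorem}

The next lemma gives the bound on $q$. The three cases are then proved in turn.

\begin{lemma}\label{lem_num}
If $q>0$, or if $H^1(\Delta,\Z)\neq0$ for some good model, then $\chi(\cO)=0$,
that is, $q=p_g+1$. If a positive power of $\omega$ has a non-zero section, then
$\omega\cdot L=0$ for every line bundle $L$.
\end{lemma}

\begin{proof}
Under the first hypotheses, $X$ has geometrically connected cyclic \'etale covers
$X'$ of arbitrarily large degree $m$, defined over finite extensions. They come
from the torsion points of $\fG$, or from the covers of $\Delta$. We may assume
that the direct image of $\cO_{X'}$ is a sum of torsion line bundles, whence
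$\chi(\cO_{X'})=m\chi(\cO_X)$. By Lemma~\ref{lem_kodaira} and
Proposition~\ref{prop_betti}, we have $p_g(X')\leq1$ and $q(X')\leq3$. So
$|\chi(\cO_{X'})|\leq2$, and $\chi(\cO_X)=0$.

Suppose that a positive power of $\omega$ has a non-zero section. An irreducible
curve $C$ with $\omega\cdot C<0$ would satisfy $C^2<0$, and would be smooth and
rational of square $-1$ by adjunction. Thus $\omega^2\geq0$. As the intersection
form is negative semi-definite, $\omega$ lies in its kernel.
\end{proof}

\subsection{Proof when $q=0$}
Here $\chi(\cO)\geq1$, so $H^1(\Delta,\Z)=0$ by Lemma~\ref{lem_num}. If $p_g=0$,
Corollary~\ref{cor_positive} contradicts Lemma~\ref{lem_kodaira}. Hence $p_g=1$,
$\chi(\cO)=2$ and $\omega\cdot\omega=0$. The Riemann--Roch formula gives
$$\dim H^0(X,\omega^{\otimes2})+\dim H^0(X,\omega^{-1})\geq2 .$$
Each term is at most one. Thus both $\omega$ and $\omega^{-1}$ have a non-zero
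section, and $\omega$ is trivial.

\subsection{Proof when $q=2$}
Here $p_g=1$ and $\chi(\cO)=0$, and $h$ is $1$ or $2$.

\begin{lemma}\label{lem_trivial}
The bundle $\omega$ is trivial.
\end{lemma}

\begin{proof}
Suppose that the divisor $D$ of a non-zero $2$-form is not zero. By
Lemma~\ref{lem_num} we have $\chi(\cO_D)=0$, so $H^1(\cO_D)\neq0$. Choose a
minimal effective divisor $Z\leq D$ with $H^1(\cO_Z)\neq0$. Let $u$ be a non-zero
section of the dualizing sheaf $\omega_Z$. It does not vanish identically on a
reduced component $C$, for it would then come from $\omega_{Z-C}$. The degree
$Z\cdot C$ of $\omega_Z$ on $C$ is therefore non-negative. Since $Z^2\leq0$, all
these degrees are zero and $u$ vanishes nowhere. It follows that
$\dim H^1(\cO_Z)=1$.

As $q=2$, some non-torsion class $v\in H^1(\fX_1,p^2\cO)$ vanishes in
$H^1(\cO_Z)$. For small $z\in\Z_p$, the bundle $L=\exp(zv)$ is trivial on $Z$, as
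one sees by exponentiating a \v Cech cochain. These bundles satisfy $\chi(L)=0$,
and they are uncountably many by Lemmas~\ref{lem_exp} and~\ref{lem_inj}. There
are only countably many effective divisors. We can thus choose $L$ so that none
of $L$, $\omega\otimes L^{-1}$ and $\omega\otimes L^{-1}(Z)$ has a non-zero
section. Then $H^1(L)=0$ and $H^2(L(-Z))=0$. The exact sequence
$0\to L(-Z)\to L\to\cO_Z\to0$ gives $H^1(\cO_Z)=0$, a contradiction.
\end{proof}

\begin{proposition}\label{prop_three}
We have $h=2$.
\end{proposition}

\begin{proof}
Suppose that $h=1$, so that $\delta=1$. Choose a primitive cocharacter $\lambda$
of $T$ outside $\Lambda\otimes\Q$, and put $c=c(\lambda)$. The group $\Lambda$
maps isomorphically onto a lattice of full rank in the one-dimensional Raynaud
extension $G/\lambda(\Gm)$. We get an exact sequence
$$1\longrightarrow\Gm\xrightarrow{\ \lambda\ }J\longrightarrow E
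\longrightarrow0 ,$$
where $E$ is an elliptic curve. Let $E'$ be the dual curve, which classifies the
extensions of $E$ by $\Gm$.

\smallskip
\emph{A morphism on the infinite cyclic cover.}
The multiplicative line bundle on $X\times J$ is an extension of $J$ by $\Gm$ over
the base $X$. Its restriction to $\lambda(\Gm)$ is the family $L_c(z)$. On the
cover $\widetilde X$ attached to $c$, this restriction has a tautological
splitting, which $\sigma$ changes by the character $z^{\pm1}$. Dividing by the
splitting gives an extension of $E$ by $\Gm$ over $\widetilde X$, that is, a
morphism
$$f:\widetilde X\longrightarrow E'\qquad\text{with}\qquad f\circ\sigma=f+e .$$
Here $e\in E'(K)$ is, up to sign, the class of $J$. By construction, the line
bundle on $\widetilde X\times J$ is the pullback of the Poincar\'e bundle of
$E'\times E$.

The differential of $\iota$ is an isomorphism, and it sends $\Lie\lambda(\Gm)$ to
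the line spanned by the image of $c$ in $H^1(X,\cO)$. We can therefore complete
$c$ to a basis $(c,y)$ of $H^1(X,\cO)$, and the pullback of $y$ to $\widetilde X$
is $f^*y_0$ for a generator $y_0$ of $H^1(E',\cO)=\Lie E$. By
Lemma~\ref{lem_trivial} and Serre duality, the alternating cup product on
$H^1(X,\cO)$ is perfect. So $c\cup y\neq0$.

Let $\fE$ be the formal completion of the minimal regular model of $E'$.
Translations by $E'(K)$ extend to $\fE$, and act on its special fibre through a
finite group. The cover $\widetilde\fX$ is the union of the translates of finitely
many affine open subsets which embed in $\fX$. On each of these, $f$ extends to a
morphism to $\fE$ after an admissible blow-up. Replacing $\fX$ by a good model
which dominates these blow-ups, we may assume that $f$ extends to
$\widetilde\fX\to\fE$. By Lemma~\ref{lem_defect}, we have $\theta(c)\notin R_0$.

Replace $\widetilde\fX$ by one of its connected components. Choose $m\geq1$ such
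that $\tau=\sigma^m$ preserves this component and $me$ acts trivially on
$\fE_k$. If $e$ is torsion, we also require that $me=0$. Put
$\fX'=\widetilde\fX/\tau^{\Z}$ and let $\pi:\widetilde\fX\to\fX'$ be the
projection. Then $\fX'$ is a good model of a finite cyclic \'etale cover $X'$ of
$X$. We mark the objects attached to it with a prime. The class of $\pi$ is
$c'=c/m$. Consider the exact sequence of sheaves on $X'$
$$0\longrightarrow\cO\longrightarrow\pi_*\cO\xrightarrow{\ \tau^*-1\ }\pi_*\cO
\longrightarrow0 .$$
Its pullback along $\cO\to\pi_*\cO$ is the extension of $\cO$ by $\cO$ of class
$\pm c'$. The connecting map $H^1(\widetilde X,\cO)\to H^2(X',\cO)$ thus sends
$f^*y_0$ to $\pm c'\cup y$. This class is not zero, as $H^2(X,\cO)$ injects into
$H^2(X',\cO)$. We conclude that
\begin{equation}\label{eq_wang}
f^*y_0\notin(\tau^*-1)\,H^1(\widetilde X,\cO).
\end{equation}
In particular $f$ is not constant. If $e$ were torsion, $f$ would descend to $X'$,
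whereas $a(X')=0$. So $e$ has infinite order.

\smallskip
\emph{The special fibre.}
The reduction of $f$ is invariant under $\tau$, so it descends to a morphism
$g:Y'\to\fE_k$. Let $\Theta$ be an ample line bundle on $\fE$, and let
$\alpha\in N'_0$ be the class of $g^*\Theta$. Since $\fE_k$ is a curve,
$\langle\alpha,\alpha\rangle=0$. On the other hand $R'\neq R'_0$: if the pullback
of $\theta(c)$ were in $R'_0$, averaging over the group of the cover would give
$\theta(c)\in R_0$. Proposition~\ref{prop_index} shows that $\alpha\in R'$.

After replacing $\Theta$ by a power, $\alpha$ is therefore the class of a line
bundle $\cM$ on $\fX'$. Taking a further power, we may assume that $g^*\Theta$ is
isomorphic to the restriction of $\cM$ to $Y'$. Denote by $t_{me}$ the translation
by $me$, and put
$$\mathcal F=f^*\Theta\otimes\pi^*\cM^{-1}\in\Pic(\widetilde\fX),\qquad
\mathcal H=t_{me}^*\Theta\otimes\Theta^{-1}\in\Pic(\fE).$$
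Both bundles are trivial modulo $\varpi$, and
$\tau^*\mathcal F\otimes\mathcal F^{-1}\simeq f^*\mathcal H$.

\smallskip
\emph{The contradiction.}
Raising to a fixed power of $p$ sends $1+\varpi\cO$ into $1+p^2\cO$. Replacing
$\Theta$ and $\cM$ by this power, we can write $\mathcal F=\exp(\xi)$ and
$\mathcal H=\exp(\zeta)$, with $\xi\in H^1(\widetilde\fX,p^2\cO)$ and
$\zeta\in H^1(\fE,p^2\cO)$. The class $(\tau^*-1)\xi-f^*\zeta$ lies in the kernel
of $\exp$, which is a quotient of $H^0(\widetilde\fX,(\cO/p^2)^\times)$. This
group has finite exponent. Indeed the global units of the reduced special fibre
of $\widetilde\fX$ form the group $k^\times$, and a fixed power of the nilradical
of $\cO/p^2$ is zero. Hence
$$f^*\zeta=(\tau^*-1)\,\xi\qquad\text{in }H^1(\widetilde X,\cO).$$
As $\Theta$ is ample and $e$ has infinite order, $\mathcal H$ has infinite order.
So $\zeta$ is not torsion, and its image in $H^1(E',\cO)$ is a non-zero multiple of
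$y_0$. This contradicts \eqref{eq_wang}.
\end{proof}

Corollary~\ref{cor_alb} now provides a non-constant morphism from $X$ to an abeloid
surface $A$. Its image is not a curve, because proper curves are projective and
$a(X)=0$. So it is surjective and generically \'etale. The pullback of a non-zero
$2$-form of $A$ is a non-zero section of $\omega\simeq\cO$, and it vanishes
nowhere. Thus $X\to A$ is finite \'etale. A connected finite \'etale cover of an
abeloid variety, with a rational point, is abeloid; this is the Serre--Lang
theorem \cite[\S18]{Mu}, whose proof applies to abeloid varieties
\cite[\S4]{HaLi}. This settles the case $q=2$.

\subsection{Proof when $q=1$}
If $h=1$, Corollary~\ref{cor_alb} gives a non-constant morphism to an elliptic
curve, which is impossible. By Proposition~\ref{prop_betti} we therefore have
$h=0$ and $b_1=1$. It remains to show that the plurigenera vanish.

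Suppose that $u$ is a non-zero section of $\omega^m$, with $m\geq1$ and divisor
$D$. Extract an $m$-th root of $u$ in the total space of $\omega$, normalize, take
a geometrically connected component and resolve its isolated singularities. We
obtain a generically finite morphism $\rho:X'\to X$ with $a(X')=0$ and
$p_g(X')\geq1$. The trace shows that $H^1(X,\cO)$ injects into the first
cohomology group of the normal cover, which in turn injects into $H^1(X',\cO)$.
Hence $q(X')\geq1$. By Lemma~\ref{lem_num} and the preceding case, the minimal
model of $X'$ is abeloid. It contains no curve, since a curve would have
infinitely many translates.

All the curves of $X'$ are thus exceptional, and their intersection matrix is
negative definite. By Lemma~\ref{lem_num}, the divisor $\rho^*D$ has degree zero
on each of them. So $D=0$. The cover $\rho$ is then cyclic and \'etale, and $X'$
has trivial canonical bundle; it is therefore minimal, hence abeloid. Let $\gamma$
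generate the group of the cover. As $h=0$, the endomorphism $\gamma^*-1$ of
$H^0(X',\Omega^1)$ is invertible. The morphism $x\mapsto\gamma(x)-x$ from $X'$ to
itself is then \'etale and proper, hence surjective. So $\gamma$ is not the
identity and has a fixed point, which is impossible for an \'etale cover. The
surface $X$ is of class VII, and Theorem~\ref{thm_main} is proved.

\end{document}
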